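# Chebyshev low-rank approximation has approximation threshold three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $r$, we find a rank-$r$ approximation of a matrix whose largest entrywise error is at most $3$ times the optimum, using a linear number of arithmetic operations. Previous guarantees grew with $r$. We also prove that no constant smaller than $3$ works for all $r$, unless P = NP. The lower bound holds even if the output may have rank $r^{2-o(1)}$. If the output may have rank exponential in $r$, the threshold is exactly $2$ for every $r\ge2$.

## 1. Introduction

Write $\|\cdot\|$ for the largest absolute value of an entry of a matrix or vector, and put
$$E_r(A)=\min\{\|A-X\|:\operatorname{rank}X\le r\}.$$
An algorithm has *ratio* $\alpha$ if it returns a matrix $X$ of rank at most $r$ with $\|A-X\|\le\alpha E_r(A)$. For fixed $r$, let $\alpha_r$ be the infimum of the ratios of deterministic polynomial-time algorithms on rational inputs.

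### Previous results

Morozov, Smirnov and Zamarashkin [MSZ] find optimal rank-one approximations by up to exponentially many runs of alternating minimization. They leave $r>1$ open. The higher-rank theory in [MZO] gives necessary conditions for optimality, but no approximation ratio.

The known ratios grow with $r$:

- Skeleton approximation gives $(r+1)^2$ [GT, S], and pseudo-skeleton approximation gives $4r$ [OZ].
- Column selection gives $r+1$ [CGK+].
- With output rank $O(r\log n)$, Woodruff and Yasuda [WY] obtain a factor of order $\sqrt r$.

For entrywise $\ell_p$ norms with fixed finite $p>2$, ratio $3+\varepsilon$ is known [BBB+], and there is an approximation scheme for even $p$ [ABH]. These results do not cover $p=\infty$.

On the negative side, Gillis and Shitov [GS] proved that computing $E_1$ exactly is NP-hard. Reductions from graph colouring give hardness for bounded low-rank matrix completion [HMRW, CH]. For our problem that method gives factors up to $2$; see Section 4.

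To my knowledge, no bound on $\alpha_r$ independent of $r$ was known.

### New results

**Theorem 1.** Fix $r\ge1$ and $\varepsilon\in(0,1]$. Given a rational $m\times n$ matrix $A$, one can compute deterministically, in polynomial time and with $O_{r,\varepsilon}(mn)$ arithmetic operations:

**(a)** a matrix $X$ of rank at most $r$ with $\|A-X\|\le\left(3-\frac2{r+1}+\varepsilon\right)E_r(A)$;

**(b)** a matrix $X$ of rank at most $(C/\varepsilon)^r$ with $\|A-X\|\le(2+\varepsilon)E_r(A)$, where $C$ is an absolute constant.

**Theorem 2.** There is an absolute constant $c_0>0$ with the following property. Fix $\varepsilon\in(0,1)$ and a sufficiently large $r$, and put $R=\lfloor c_0\varepsilon^4r^2/\ln^2r\rfloor$. For matrices with entries in $\{0,\pm1,\pm3\}$, it is NP-hard to distinguish
$$E_r(A)\le1+\varepsilon\qquad\text{from}\qquad E_R(A)>3-\varepsilon .$$

**Corollary.** If P ≠ NP, then
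$$3-O\big(r^{-1/4}\sqrt{\log r}\big)\ \le\ \alpha_r\ \le\ 3-\frac2{r+1}\qquad(r\ge2).$$
Thus $3$ is the least ratio achievable in polynomial time for every fixed rank.

Two shorter results complement these. The first shows that the factor in Theorem 1(b) is optimal for every $r\ge2$.

**Theorem 3.** For every fixed $R\ge2$ and $\varepsilon\in(0,1)$, it is NP-hard to distinguish $E_2(A)\le1$ from $E_R(A)>2-\varepsilon$.

**Theorem 4.** We have $\alpha_1\le3/2$. If P ≠ NP, then $\alpha_1\ge9/8$.

In particular, unless P = NP, no rank admits an approximation scheme. The constant hidden in the running time of Theorem 1 is very large, so that theorem is a complexity result rather than a practical method.

### The source of hardness

A *4-to-1 game* is a bipartite multigraph with sides $W,Z$, a probability distribution on its edges, and finite alphabets $L,L'$. Each edge $e$ carries a map $\pi_e:L\to L'$ whose fibres have size at most $4$. A labelling $\varphi$ satisfies $e=(w,z)$ if $\pi_e(\varphi(w))=\varphi(z)$. The *value* is the largest probability, over all labellings, that a random edge is satisfied.

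**Theorem A** (Fei, Minzer and Wang [FMW, Theorem 1.6]). For every $\delta>0$ there are fixed alphabets for which it is NP-hard to distinguish satisfiable 4-to-1 games from those of value at most $\delta$.

This is Khot's $d$-to-1 conjecture for $d=4$. It also follows from the 2-to-1 theorem of [OAI]. Both sources are 2026 preprints. Theorems 2 and 3 and the lower bound in the Corollary rely on Theorem A. Theorems 1 and 4 do not.

We also use the following standard fact.

**Fact B.** Every finite set of vectors contains a basis of its span in which all vectors of the set have coordinates in $[-1,1]$.

To see this, choose a basis of maximal volume and apply Cramer's rule.

## 2. The algorithm

For a matrix $Y$, let $\operatorname{ac}(Y)=\{Y\lambda:\|\lambda\|_1\le1\}$. This is $\{0\}$ if $Y$ has no columns. We write $a_j$ and $x_j$ for the columns of $A$ and $X$.

The first lemma says that farthest-point selection needs only boundedly many steps, however large $\|A\|/E_r(A)$ is. It is a noisy relative of the $\varepsilon$-kernels of [AHV].

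**Lemma 5.** Let $\operatorname{rank}X\le r$, $\|A-X\|\le\tau$, $0<\varepsilon\le1$ and $N=\lfloor(9/\varepsilon)^r\rfloor$. Suppose that for $t=0,\dots,N$:

- $Y_t$ is an $m\times t$ matrix with $\|Y_t-(x_{j_1},\dots,x_{j_t})\|\le\theta$;
- the index $j_{t+1}$ attains $\delta_t=\max_j\operatorname{dist}\big(a_j,(1+\varepsilon)\operatorname{ac}(Y_t)\big)$.

Then $\delta_t\le(1+\varepsilon)^2(\tau+\theta)$ for some $t\le N$.

*Proof.* Put $b=(1+\varepsilon)(\tau+\theta)$, $P=\operatorname{ac}(X)$ and $P_t=\operatorname{ac}(x_{j_1},\dots,x_{j_t})$. For every $j$,
$$\big|\operatorname{dist}(x_j,(1+\varepsilon)P_t)-\operatorname{dist}(a_j,(1+\varepsilon)\operatorname{ac}(Y_t))\big|\le b .$$
Suppose that $\delta_t>(1+\varepsilon)b$ for all $t\le N$. Then
$$\operatorname{dist}(x_{j_{t+1}},(1+\varepsilon)P_t)\ge\delta_t-b>\varepsilon\delta_t/2. \tag{1}$$
By convexity and symmetry, every point of $P$ is within $\delta_t+b\le2\delta_t$ of $(1+\varepsilon)P_t$.

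If $x_{j_{t+1}}-x_{j_s}\in\frac\varepsilon4P$ for some $s\le t$, then $x_{j_{t+1}}$ is within $\varepsilon\delta_t/2$ of
$$x_{j_s}+\tfrac\varepsilon4(1+\varepsilon)P_t\subseteq(1+\varepsilon)P_t .$$
This contradicts (1). Hence the $N+1$ sets $x_{j_s}+\frac\varepsilon8P$ are disjoint. They all lie in $(1+\frac\varepsilon8)P$. Comparing volumes in the span of $P$ gives $N+1\le(1+8/\varepsilon)^r\le(9/\varepsilon)^r$, a contradiction. ∎

Each distance in the lemma is the value of a linear program with boundedly many variables and $O_{r,\varepsilon}(m)$ constraints. By Megiddo's algorithm [M], one step takes $O_{r,\varepsilon}(mn)$ operations. The step also produces a matrix $\Lambda$ with $\|A-Y_t\Lambda\|=\delta_t$.

**Proof of Theorem 1(b).** Run the procedure with $Y_t=(a_{j_1},\dots,a_{j_t})$ and return the best approximation found. Lemma 5 applies with $\theta=\tau=E_r(A)$. Rescale $\varepsilon$. ∎

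For part (a) we need matrices $Y_t$ of rank at most $r$. We first estimate $E_r(A)$, using a known type of bound for complete pivoting; compare [CKM].

**Lemma 6.** In $O(rmn)$ operations one can compute a number $\Delta$ with $E_r(A)\le\Delta\le2^{2r+1}E_r(A)$.

*Proof.* Run Gaussian elimination with complete pivoting. If it ends within $r$ steps, take $\Delta=0$. Otherwise let $p_1,\dots,p_{r+1}$ be the first pivots and take $\Delta=|p_{r+1}|$. This is the norm of the residual after $r$ steps, so $E_r(A)\le\Delta$.

The pivot submatrix is $M=L\operatorname{diag}(p_l)U$, where $L$ and $U$ are unit triangular with entries in $[-1,1]$. Row $l$ of $L^{-1}$ and column $l$ of $U^{-1}$ have $\ell_1$ norm at most $2^{l-1}$. Also $|p_{l+1}|\le2|p_l|$. So the sum $S$ of the absolute entries of $M^{-1}$ satisfies
$$S\le\sum_{l=1}^{r+1}4^{l-1}2^{r+1-l}/\Delta\le2^{2r+1}/\Delta .$$
Some matrix $F$ with $\|F\|\le E_r(A)$ makes $M-F$ singular. If $0\ne z=M^{-1}Fz$, then $\|z\|_1\le S\,E_r(A)\|z\|_1$. Thus $E_r(A)\ge1/S$. ∎

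**Lemma 7.** Given an $m\times t$ matrix $B$ and $\tau>0$, one can compute in $O_{r,t,\varepsilon}(m)$ operations a list of $O_{r,t,\varepsilon}(1)$ matrices of rank at most $r$ with the following property. Every $Z$ with $\operatorname{rank}Z\le r$ and $\|B-Z\|\le\tau$ is within
$$\theta=\left(\tfrac{2r}{r+1}+3\varepsilon\right)\tau$$
of a member of the list.

*Proof.* Let $b_i,z_i\in\mathbb R^t$ be the rows of $B$ and $Z$.

*Finding the row space.* Apply Lemma 5 with $A=X=B^T$, rank bound $t$, accuracy parameter $1$, and both error parameters zero. It finds a set $I$ of $O_t(1)$ rows such that
$$b_i=\sum_{l\in I}\lambda_{il}b_l,\qquad\sum_{l\in I}|\lambda_{il}|\le2\qquad\text{for all }i.$$
Then $z_i=\sum_l\lambda_{il}z_l+e_i$ with $\|e_i\|\le3\tau$.

Apply Fact B to the vectors $z_l$ $(l\in I)$ together with all the $e_i$. This gives a basis of the row space of $Z$ in which each $z_i$ has coordinates in $[-3,3]$. Each basis vector lies in a cube of radius $3\tau$ centred at $0$ or at some $b_l$ with $l\in I$.

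These cubes are known to the algorithm. Take an $\varepsilon\tau/(3r)$-dense grid in their union, and enumerate all subspaces $H$ spanned by at most $r$ grid points. There are $O_{r,t,\varepsilon}(1)$ of them. One of them satisfies
$$\operatorname{dist}(z_i,H)\le\varepsilon\tau\quad\text{for all }i. \tag{2}$$

*Choosing the rows.* For each $H$, put
$$C_i=\{h\in H:\|h-b_i\|\le(1+\varepsilon)\tau\}.$$
Discard $H$ if some $C_i$ is empty. Otherwise choose $y_i\in H$ minimizing $\max_{h\in C_i}\|y_i-h\|$, and add the matrix with rows $y_i$ to the list. Each $y_i$ is found by linear programs of bounded size: compute the range of each coordinate on $C_i$, then minimize the largest deviation.

We use Bohnenblust's radius bound. The average of any $r+1$ points of $C_i$ is within $\frac r{r+1}\operatorname{diam}C_i$ of each of them. Since $\dim H\le r$, Helly's theorem gives a point of $H$ within that distance of all of $C_i$.

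If $H$ satisfies (2), then $C_i$ contains a point within $\varepsilon\tau$ of $z_i$. Therefore
$$\|y_i-z_i\|\le\tfrac r{r+1}\cdot2(1+\varepsilon)\tau+\varepsilon\tau\le\theta. \qquad ∎$$

**Proof of Theorem 1(a).** If $\Delta=0$, return $A$. Otherwise Lemma 6 gives $O(r/\varepsilon)$ candidates for $\tau$, one of which lies in $[E_r(A),(1+\varepsilon)E_r(A)]$.

For each candidate, explore a tree of depth $N$. At the root, $Y_0$ is empty. At a node with selected indices $j_1,\dots,j_t$, apply Lemma 7 to $(a_{j_1},\dots,a_{j_t})$. For every $Y_t$ in the list, perform one step of Lemma 5, record the approximation $Y_t\Lambda$, and create a child by appending $j_{t+1}$. The tree has bounded size, and every recorded matrix has rank at most $r$.

Fix an optimal $X$. For the correct $\tau$, Lemma 7 shows that some branch satisfies the hypotheses of Lemma 5 throughout. So the best recorded error is at most
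$$(1+\varepsilon)^3\left(3-\tfrac2{r+1}+3\varepsilon\right)E_r(A).$$
Replace $\varepsilon$ by a suitably smaller rational number. All numbers come from boundedly many rounds of elimination and linear programming, so their bit lengths are polynomial. ∎

## 3. Hardness of every factor below three

We prove the following statement.

**Proposition 8.** Let $R\ge2$, and suppose that $\mathbb{RP}^R$ has a simplicial triangulation with $k$ vertices. Fix $r\ge1$ and $\eta\in(0,1)$. There is a polynomial-time reduction from 3-SAT to matrices with entries in $\{0,\pm1,\pm3\}$ such that

- satisfiable formulas give $E_r(A)\le1+48\sqrt{(\ln k)/r}$;
- unsatisfiable formulas give $E_R(A)>3-\eta$.

Adiprasito, Avvakumov and Karasev [AAK] constructed such triangulations with $\ln k=O(\sqrt R\ln R)$. Theorem 2 follows by taking $\eta=\varepsilon$ and $c_0$ small. The lower bound in the Corollary follows by taking $R=r$ and letting $\eta\to0$.

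The idea is as follows. At error below $3$, the entries $\pm3$ force signs, and the Borsuk–Ulam theorem will show that these signs need rank greater than $R$. At error $1$, an entry $\sigma=\pm1$ accepts both $0$ and $2\sigma$. This freedom lets a satisfying labelling produce a sparse factorization, which compresses to dimension $O(\log k)$. The two cases separate because $\log k=o(R)$. The same triangulations are used to study sign rank in [FHV].

### 3.1 Completing random words

For a probability measure $\mu$ on a finite set $\Omega$, let $\mu_s=(1-s)\mu+s\delta_*$, where $*$ is a new symbol.

**Lemma 9.** Let $\mu$ have full support on $\Omega$, and let $\omega,\beta,\gamma\in(0,1)$. There is a constant $K_0$ with the following property. For every finite set $L$ and every $\mathcal A\subseteq\Omega^L$ with $\mu^{\otimes L}(\mathcal A)\ge\omega$, there is $J\subseteq L$ with $|J|\le K_0$ such that
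$$\Pr_{\xi\sim\mu_\beta^{\otimes L}}\big[\exists x\in\mathcal A:\ x_\ell=\xi_\ell\text{ whenever }\ell\notin J\text{ and }\xi_\ell\ne*\big]\ge1-\gamma .$$

We use Friedgut's junta theorem in its form for finite product spaces ([F]; [O, §10.3]). Let $f$ be a $\{0,1\}$-valued function of i.i.d. coordinates whose atoms have probability at least $\lambda$, and suppose that $\sum_\ell\mathbb E\operatorname{Var}_\ell f\le I$. Then, for each $\zeta>0$, $f$ agrees with probability at least $1-\zeta$ with a Boolean function of $O_{\lambda,I,\zeta}(1)$ coordinates. Combining this theorem with a derivative formula is an idea of Dinur and Safra [DS].

*Proof.* Let $f(\xi)=1$ if the stars of $\xi$ can be filled in to give a member of $\mathcal A$, and let $f(\xi)=0$ otherwise. Replacing a letter by a star never decreases $f$.

The function $\Phi(s)=\mathbb E_{\mu_s^{\otimes L}}f$ is nondecreasing and takes values in $[\omega,1]$. Choose $s\in[\beta/2,\beta]$ with $\Phi'(s)\le2/\beta$. The differences $f(\xi^{\ell\leftarrow*})-f(\xi)$ lie in $\{0,1\}$. Hence, under $\mu_s^{\otimes L}$,
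$$\sum_\ell\mathbb E\operatorname{Var}_\ell f\le\sum_\ell\mathbb E\big[f(\xi^{\ell\leftarrow*})-f(\xi)\big]=(1-s)\Phi'(s)\le2/\beta .$$

The atoms of $\mu_s$ are bounded below in terms of $\mu$ and $\beta$. So there is a Boolean function $h$, depending on a set $J$ of at most $K_0$ coordinates, with $\Pr[f\ne h]\le\omega\gamma/2$. Then $\Pr[h=1]\ge\omega/2$, and so $\Pr[f=1\mid h=1]\ge1-\gamma$.

Consequently $f=1$ with probability at least $1-\gamma$ for some fixed value of $\xi|_J$. Replacing this value by stars, and then increasing $s$ to $\beta$, cannot lower that probability. ∎

### 3.2 The sphere

Lift the triangulation of $\mathbb{RP}^R$ to a triangulation $\Sigma$ of the sphere $S^R$. Its vertex set $V$ consists of $k$ antipodal pairs $\{a,-a\}$. No face contains an antipodal pair. Moreover,
$$\text{for any faces }F,G,\text{ the face }F\text{ does not meet both }G\text{ and }-G. \tag{3}$$
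Indeed, suppose that $a\in F\cap G$, $b\in F$ and $-b\in G$. Then $b\ne\pm a$. The edges $\{a,b\}$ and $\{a,-b\}$ are two different lifts of one edge, both starting at $a$. This is impossible in a covering.

Using barycentric coordinates, regard a point of $\Sigma$ as a probability measure $p$ on $V$ whose support is a face. Write $\bar p$ for its antipode. Set
$$t=R+1,\qquad\beta=1/(4t^2).$$
Take an iterated barycentric subdivision in which every simplex has diameter at most $\beta$ in total variation. Let $\mathcal P$ be its vertex set. A *cell* is an ordered $R$-simplex $(p_1,\dots,p_t)$ of the subdivision. For each cell, $\bigcup_i\operatorname{supp}p_i$ is a face of $\Sigma$.

Call a map $g:\mathcal P\to\mathbb R^R$ *odd* if $g(\bar p)=-g(p)$. The Borsuk–Ulam theorem, applied to the piecewise linear extension of $g$, gives:
$$\text{every odd }g\text{ has a cell with }0\in\operatorname{conv}\{g(p_1),\dots,g(p_t)\}. \tag{4}$$

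### 3.3 The matrix

Take a game from Theorem A. The constant $\delta$ is chosen in §3.5 and depends only on the triangulation and $\eta$.

**Rows** are triples $\rho=(w,p,x)$ with $w\in W$, $p\in\mathcal P$ and $x\in(\operatorname{supp}p)^L$. The *opposite* row is $\bar\rho=(w,\bar p,-x)$.

A **column** $c$ consists of:

- edges $e_1,\dots,e_t$, not necessarily distinct, where $e_i=(w_i,z)$ for a common $z\in Z$;
- a cell $(p_1,\dots,p_t)$;
- words $x^i\in(\operatorname{supp}p_i)^L$ for $i=1,\dots,t$.

We require that, for every $j\in L'$,
$$S_c(j):=\{x^i_\ell:\ 1\le i\le t,\ \pi_{e_i}(\ell)=j\}\quad\text{has at most 12 elements.} \tag{5}$$
The column $c$ *marks* the rows $(w_i,p_i,x^i)$. Let $F_c$ be the face $\bigcup_i\operatorname{supp}p_i$.

For $\rho=(w,p,x)$, put $\sigma(\rho,c)=1$ if $\operatorname{supp}p$ meets $F_c$, put $\sigma(\rho,c)=-1$ if it meets $-F_c$, and put $\sigma(\rho,c)=0$ otherwise. This is well defined by (3). Define
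$$A(\rho,c)=\begin{cases}3\sigma(\rho,c)&\text{if }c\text{ marks }\rho\text{ or }\bar\rho,\\ \sigma(\rho,c)&\text{otherwise.}\end{cases}$$
Then $A(\rho,c)=3$ when $c$ marks $\rho$, and $A(\bar\rho,c)=-A(\rho,c)$.

The reduction outputs one row from each opposite pair. Since $t,\mathcal P,V,L,L'$ are fixed, it runs in polynomial time. Any approximation of the output matrix extends to all rows by $X(\bar\rho,c)=-X(\rho,c)$, with the same rank and error. We use this extension below.

### 3.4 Completeness

Let $\varphi$ satisfy every edge. Give the row $\rho=(w,p,x)$ the vertex $a_\rho=x_{\varphi(w)}\in\operatorname{supp}p$. Give the column $c$ the set $S_c=S_c(\varphi(z))\subseteq F_c$. Put
$$X^0(\rho,c)=2\cdot\mathbf 1[a_\rho\in S_c]-2\cdot\mathbf 1[-a_\rho\in S_c].$$
By (3), $X^0(\rho,c)\in\{0,2\sigma(\rho,c)\}$.

If $c$ marks $\rho$, then $a_\rho\in S_c$, because the corresponding edge is satisfied. In that case $X^0(\rho,c)=2$ and $X^0(\bar\rho,c)=-2$. Hence $\|A-X^0\|\le1$.

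There are unit vectors $f_a\in\mathbb R^r$, for $a\in V$, with $f_{-a}=-f_a$ and
$$|\langle f_a,f_b\rangle|\le2\sqrt{(\ln k)/r}\qquad(b\ne\pm a).$$
To find them, choose an independent uniform vector of $\{\pm r^{-1/2}\}^r$ for each antipodal pair. By Hoeffding's inequality, each of the $\binom k2$ conditions fails with probability at most $2k^{-2}$.

The matrix
$$X(\rho,c)=2\Big\langle f_{a_\rho},\sum_{b\in S_c}f_b\Big\rangle$$
has rank at most $r$. Since $|S_c|\le12$, we have $\|X-X^0\|\le48\sqrt{(\ln k)/r}$. This proves the first assertion of Proposition 8.

### 3.5 Soundness

Suppose that the game has value at most $\delta$, and that some $X$ of rank at most $R$ satisfies $\|A-X\|\le3-\eta$. We derive a contradiction.

**Step 1: discretize the rows.** We have $\|X\|\le6$. Fact B, applied to the rows of $X$, gives
$$X(\rho,c)=\langle u_\rho,v_c\rangle,\qquad u_\rho\in[-1,1]^R,\quad v_c\in[-6,6]^R,\quad u_{\bar\rho}=-u_\rho .$$
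Round each coordinate of $u_\rho$ towards zero to a multiple of $\eta/(12R)$. The resulting vectors $\hat u_\rho$ lie in a finite set $\Gamma$ that depends only on $R$ and $\eta$. They satisfy $\hat u_{\bar\rho}=-\hat u_\rho$. Since $X(\rho,c)\ge\eta$ on marked entries,
$$\langle\hat u_\rho,v_c\rangle\ge\eta/2\quad\text{whenever }c\text{ marks }\rho. \tag{6}$$

**Step 2: extract maps and lists.** For each pair $(w,p)$, let $g_w(p)$ be a most likely value of $\hat u_{(w,p,x)}$ when $x\sim p^{\otimes L}$. Break ties so that each $g_w:\mathcal P\to\Gamma$ is odd. The set
$$\mathcal A_{w,p}=\{x:\hat u_{(w,p,x)}=g_w(p)\}$$
has measure at least $1/|\Gamma|$.

Apply Lemma 9 to this set, with $\mu=p$, $\omega=1/|\Gamma|$, our $\beta$, and $\gamma=1/(2t)$. Let $J_w\subseteq L$ be the union over $p\in\mathcal P$ of the resulting sets, with an arbitrary element added if it is empty.

Then $|J_w|\le K$ for a constant $K$, and there are at most $T=|\Gamma|^{|\mathcal P|}$ possible maps $g_w$. Neither $K$ nor $T$ depends on the game or its alphabets. We may therefore fix in advance
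$$\delta<T^{1-t}/(t^2K^2).$$

**Step 3: find equal maps with disjoint projected lists.** Choose $z$ from the marginal of the edge distribution. Given $z$, choose edges $e_i=(w_i,z)$, $i=1,\dots,t$, independently. By convexity,
$$\Pr[g_{w_1}=\dots=g_{w_t}]\ge T^{1-t}.$$
We also have
$$\Pr[\pi_{e_1}(J_{w_1})\cap\pi_{e_2}(J_{w_2})\ne\emptyset]\le K^2\delta .$$
To see this, label each $w$ by a uniform element of $J_w$. Label each $z$ by choosing a random edge $(w',z)$ and projecting an independent uniform element of $J_{w'}$ along it. The expected value of this labelling is at least $K^{-2}$ times the probability above, and it is at most $\delta$.

By a union bound and the choice of $\delta$, there are edges $e_1,\dots,e_t$ at a common $z$ such that

- all the maps $g_{w_i}$ equal one map $g$;
- the sets $\pi_{e_i}(J_{w_i})$ are pairwise disjoint.

Fix these edges. Fix also a cell $(p_1,\dots,p_t)$ given by (4) for $g$.

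**Step 4: build a column.** We find words $x^i\in\mathcal A_{w_i,p_i}$ that satisfy (5).

Put $\nu_i=(1-\beta)p_i+\beta\delta_*$, and put $\nu(a)=(1-\beta)\min_ip_i(a)$ for $a\in V$. The cell has diameter at most $\beta$, so $\nu$ has mass at least $1-t\beta$. Thus $\nu^{\otimes4}$ has mass at least $1-4t\beta=1-1/t$.

Let $\kappa$ be $\nu^{\otimes4}$ normalized to a probability measure on $V^4$. Since $(1-1/t)\kappa\le\nu^{\otimes4}\le\nu_i^{\otimes4}$, there are probability measures $\kappa_i$ with
$$\nu_i^{\otimes4}=(1-\tfrac1t)\kappa+\tfrac1t\kappa_i. \tag{7}$$

Generate words $\xi^1,\dots,\xi^t$ by doing the following independently for each $j\in L'$.

1. Draw a *common* 4-tuple from $\kappa$, and independently draw a uniform *owner* in $\{1,\dots,t\}$.
2. The owner $i$ receives a fresh tuple drawn from $\kappa_i$. Every other index receives the common tuple.
3. Each index $i$ writes the first $|\pi_{e_i}^{-1}(j)|$ entries of its tuple into the positions $\pi_{e_i}^{-1}(j)$ of $\xi^i$.

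By (7), $\xi^i$ has distribution $\nu_i^{\otimes L}$. By Step 2 and a union bound, with probability at least $1/2$ there are words $x^i\in\mathcal A_{w_i,p_i}$, for all $i$ at once, such that $x^i$ agrees with $\xi^i$ outside $J_{w_i}$ and the starred positions. Fix such an outcome and such words.

Consider $j\in L'$. At most one index $i$ has $j\in\pi_{e_i}(J_{w_i})$. The common tuple contains no stars. So, apart from that index and the owner, every $x^i$ uses only letters of the common tuple on $\pi_{e_i}^{-1}(j)$. Each of the two exceptions contributes at most four further letters. Thus (5) holds, and we have built a column $c$.

**Step 5: conclude.** The column $c$ marks the rows $(w_i,p_i,x^i)$, whose rounded vectors are $g(p_i)$. By (6),
$$\langle g(p_i),v_c\rangle\ge\eta/2\qquad(i=1,\dots,t).$$
This contradicts $0\in\operatorname{conv}\{g(p_1),\dots,g(p_t)\}$. Proposition 8, Theorem 2 and the Corollary follow. ∎

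## 4. Proof of Theorem 3

The argument adapts the colouring reduction of [HMRW]. By Theorem A and [GuS], for every fixed $q\ge3$ it is NP-hard to distinguish 3-colourable graphs from graphs that are not $q$-colourable [FMW, Corollary 1.7]. Take $q\ge(1+16/\varepsilon)^R$.

Orient the graph. Index the rows of $A$ by vertices and the columns by edges. The column of $(a,b)$ has entry $2$ at $a$, entry $-2$ at $b$, and zeros elsewhere.

Given a proper 3-colouring $\chi$, put
$$X(v,(a,b))=\mathbf 1[\chi(v)=\chi(a)]-\mathbf 1[\chi(v)=\chi(b)].$$
Then $\|A-X\|\le1$. The three possible rows of $X$ sum to zero, so $\operatorname{rank}X\le2$.

Conversely, let $\operatorname{rank}X\le R$ and $\|A-X\|\le2-\varepsilon$. Rows of adjacent vertices are at distance at least $2\varepsilon$. All rows lie in a ball of radius $4$ in a normed space of dimension at most $R$. That ball is covered by at most $(1+16/\varepsilon)^R$ balls of radius $\varepsilon/2$. Assigning each vertex a ball that contains its row gives a proper $q$-colouring. ∎

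## 5. Rank one: proof of Theorem 4

### Lower bound

We use products along cycles, as in [GS]. Reduce from 2-colourability of 3-uniform hypergraphs, which is NP-complete.

Index rows and columns by pairs (hyperedge, vertex of that hyperedge). Order the three indices of each hyperedge cyclically. Put $a_{ii}=6$. Put $a_{ij}=-3$ if $j$ is the successor of $i$, and $a_{ij}=5$ if $i\ne j$ have the same vertex. All other entries are $0$.

Suppose that a proper colouring gives signs $s_i=\pm1$. Each hyperedge has exactly one successor pair $i\to j$ with equal signs. Put $\lambda_j=2$ for these indices $j$, and $\lambda_j=1$ for all others. The rank-one matrix $x_{ij}=2s_is_j\lambda_i/\lambda_j$ has entries of modulus $1$, $2$ or $4$. It equals $2$ on the diagonal and $1$ on successor pairs with equal signs. So its error is at most $4$.

Conversely, let $X=uv^T$ have error below $9/2$. Then $x_{ii}>3/2$, and $x_{ij}>0$ when $i$ and $j$ have the same vertex. So $\operatorname{sign}u_i=\operatorname{sign}v_i$ defines a colouring of the vertices. On a monochromatic hyperedge $i\to j\to l\to i$, the entries $x_{ij},x_{jl},x_{li}$ would lie in $(0,3/2)$. This contradicts $x_{ij}x_{jl}x_{li}=x_{ii}x_{jj}x_{ll}$.

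Hence it is NP-hard to distinguish $E_1(A)\le4$ from $E_1(A)\ge9/2$.

### Upper bound

By Lemma 6 and scaling, it suffices to find error $3/2+O(\varepsilon)$ when some $X=uv^T$ has error at most $1$.

**Case 1: some $|a_{kl}|>9$.** Join row $i$ to column $j$ when $|a_{ij}|>1$. If $|a_{ij}|>3/2$, then $|x_{il}x_{kj}|=|x_{ij}x_{kl}|>4$. Thus $|a_{il}|>1$ or $|a_{kj}|>1$, so the edge $ij$ lies in the component of the edge $kl$.

On this component the coordinates of $u$ and $v$ are nonzero, and the signs $s_j$ of the $v_j$ are determined up to a global flip. As in [GS], the substitution $y_j=1/|v_j|$ and a rescaling give the feasible linear program
$$|a_{ij}y_j-s_ju_i|\le y_j,\qquad y_j\ge1,$$
with $i,j$ ranging over the component. Solve it, and set all other coordinates of $u$ and $v$ to zero. The error is at most $3/2$.

**Case 2: $\|A\|\le9$.** We may take $\|u\|,\|v\|\le4$. Round their coordinates towards zero to multiples of $\varepsilon/8$, and divide $A$ and $u$ by $1+\varepsilon$. We now have a solution of error at most $1$ with coordinates in a known set $D$ of bounded size. We may assume that it is nonzero, since we also try the zero matrix.

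Enumerate the position and value of a coordinate of largest modulus in each of $u$ and $v$. Let $U$ and $V$ be these moduli. Give those two coordinates singleton lists. Give the other rows the list $D\cap[-U,U]$ and the other columns the list $D\cap[-V,V]$.

Repeatedly delete a value $x$ from the list of row $i$ if some column $j$ has no listed value $y$ with $|a_{ij}-xy|\le1$. Do the same for columns. For the correct guess, the true values survive. Because of the two singleton lists, row lists end with diameter at most $2/V$, and column lists with diameter at most $2/U$.

Call a list *mixed* if it has both a positive and a negative value. For each list let $g=\sqrt{|\min\cdot\max|}$. Assign coordinates as follows.

- An unmixed list receives $g$, with the sign of the list.
- A mixed list receives $\pm g/\sqrt2$. Choose these signs so that, for each mixed row $i$ and mixed column $j$ with $|a_{ij}|>1$, their product has the sign of $a_{ij}$.

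The sign conditions form a linear system over $\mathbb F_2$. It is solvable because the true signs satisfy it.

Consider an entry $a$, and let $g$ and $h$ be the geometric means for its row and column. We may flip the sign of the row or column in the analysis.

*Neither list is mixed.* Let their extreme values be $0\le x_-\le x_+$ and $0\le y_-\le y_+$. Each extreme value has a compatible partner, so both $x_-y_+$ and $x_+y_-$ lie in $[a-1,a+1]$. So does their geometric mean $gh$. The error is at most $1$.

*Exactly one list is mixed.* Say the row has extremes $-p<0<q$, the column has extremes $0\le y_-\le y_+$, and $a\ge0$. Then $py_-\le1-a$ and $qy_+\le2$. Hence $gh/\sqrt2\le\sqrt{1-a}$, and the error is at most $a+\sqrt{1-a}\le5/4$.

*Both lists are mixed.* Let their extremes be $-p,q$ and $-p',q'$. Then $g\le(p+q)/2\le1/V$ and $h\le V$, so $gh\le1$. If $|a|\le1$, the error is at most $1+gh/2\le3/2$. Otherwise we may assume $a>1$. Then $pp'\ge a-1$ and $qq'\ge a-1$, so $gh\ge a-1$. The error is $a-gh/2\le1+gh/2\le3/2$.

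Approximating the square roots by rationals adds at most $\varepsilon$ to the error. ∎

## 6. What remains open

We have determined $\sup_r\alpha_r=\lim_r\alpha_r=3$, assuming P ≠ NP, but not any individual $\alpha_r$. For example, our bounds give $2\le\alpha_2\le7/3$. We also do not know at which output rank, between $r^{2-o(1)}$ and $2^{O(r)}$, the threshold falls from $3$ to $2$.
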